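\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\PP{\mathbb P}
\newcommand\Q{\mathbb Q}
\newcommand\Gm{\mathbb G_m}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\DeclareMathOperator\mult{mult}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\Sing{Sing}

\begin{document}

\title{\bfseries Exponential negativity on blow-ups\\ of the plane at rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

This paper deals with the question of how negative a curve can be on the
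blow-up of the projective plane at $r$ points with rational coordinates.
We show that the negativity can grow exponentially with $r$, and that
Seshadri constants on such surfaces can be exponentially small.

The Bounded Negativity Conjecture predicts that on every smooth complex
projective surface the self-intersection numbers of irreducible curves
are bounded from below (see \cite{Har10,BHK}). It is open already for
blow-ups of the plane. The statement is true for curves of bounded
geometric genus \cite{Hao}, whereas in positive characteristic it fails
even on rational surfaces \cite{CvD}.

A line through $r$ blown-up points has self-intersection $1-r$, so the
best bound one could hope for is linear in $r$. The
\emph{Harbourne constants} were introduced in \cite{BDH} in order to
test this possibility. For a reduced plane curve $C$ and a set $\Sigma$
of $r$ distinct points one puts
$$
   H(C,\Sigma)=\frac1r\Big((\deg C)^2-\sum_{p\in\Sigma}(\mult_pC)^2\Big),
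$$
and asks whether these numbers are bounded from below. For arrangements
of lines they are at least $-4$, and at least $-3$ in the real case
\cite{BDH}. Roulleau \cite{Rou} approached $-4$ with configurations of
cubics, and Pokora and Ro\'e \cite{PR} lowered Harbourne constants by
pulling back curves under ramified maps. We refer to \cite{Har18} for a
survey. In all published examples in characteristic zero that we know
of, the negativity is at most linear in $r$.

Here we consider the problem with the field of definition kept fixed.
This is a natural restriction. A negative curve is determined by its
numerical class, so a complex surface and all of its negative curves are
defined over a single finitely generated field. Fixing the field rules
out the usual source of special configurations, namely roots of unity
and torsion points of growing order. We treat the most restrictive case,
that of the field $\Q$, and prove:

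\begin{theorem*}
For every $r\ge50$ there are $r$ distinct points in $\PP^2(\Q)$ whose
blow-up contains a smooth, geometrically irreducible curve $C$, defined
over $\Q$, with
$$
   C^2\le-2^{\,r/24-3}.
$$
\end{theorem*}

Thus over no field of characteristic zero can the negativity of curves
on blow-ups at rational points be bounded by a polynomial in the number
of points. In particular, the Harbourne constants of rational point sets
tend to $-\infty$ at an exponential rate, even for irreducible curves.

Seshadri constants show the same behavior. Recall that for an ample line
bundle $L$ on a surface one defines
$$
   \eps(L,x)=\inf_{C\ni x}\frac{L\cdot C}{\mult_xC}.
$$
Miranda observed that these numbers can be arbitrarily small on blow-ups
of the plane (\cite[Example 5.2.1]{Laz}; see \cite{HP} for blow-ups of
other surfaces). His construction uses the base points of a pencil, and
it needs more than $m^2$ points to reach the value $1/m$. We show that
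$O(\log m)$ rational points are enough.

\begin{theorem*}
For every $r\ge50$ there are a blow-up $Y$ of the plane at $r$ distinct
points of $\PP^2(\Q)$, an ample line bundle $L$ on $Y$, and a point
$x\in Y(\Q)$ with
$$
   \eps(L,x)\le2^{\,3-r/48}.
$$
\end{theorem*}

We stress that these results do not decide the Bounded Negativity
Conjecture itself. The number of points in our examples grows
logarithmically with the negativity, and the method cannot keep it
bounded (Remark \ref{limit}).

The construction starts from the graph of a rational function with
exactly three critical points, each of index $n$. The graph has contact
of order $n$ with three fibers of $\PP^1\times\PP^1$, and removing these
tangencies takes $3n$ blow-ups. A cyclic cover of degree $n$ turns such
a tangency into an ordinary $n$-fold point, which a single blow-up
resolves. This local mechanism also appears in Rollenske's work on
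irrational Seshadri constants \cite{Rol}. We apply it to a cover which
is totally ramified over all three fibers and is nevertheless a rational
surface. It is a surface with a $\Gm$-action and three multiple fibers,
of the kind studied by Orlik and Wagreich \cite{OW}. Its resolution is
governed by the Euclidean algorithm, and for Fibonacci numbers $n$ it
has only $O(\log n)$ components.

The paper is arranged as follows. In Section 1 we write down the curves
and determine their branches at infinity. Section 2 contains the
computation of the self-intersection number and the count of the
blow-ups, which together give the first theorem. Seshadri constants are
treated in Section 3. In Section 4 we prove three elementary lemmas that
are needed along the way.

All surfaces, curves and morphisms that we construct are defined over
$\Q$. Irreducibility, multiplicities and intersection numbers always
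refer to the associated complex varieties.

\section{A cyclic cover of the line}

Throughout this section $n=2m+1\ge3$ is an odd integer, $a$ is a positive
integer prime to $n$, and $d=3m+1$. We begin with the rational function
mentioned above. It is a Belyi map of single-cycle type (see
\cite{ABE}). We include a short construction.

\begin{lemma}\label{belyi}
There is a function $\phi\in\Q(t)$ of degree $d$ which fixes $0$, $1$
and $\infty$, has ramification index $n$ at each of these points, and is
unramified elsewhere.
\end{lemma}

\begin{proof}
Consider the equation
$$
   t^nA+(1-t)^nB=G
$$
for polynomials $A,B,G\in\Q[t]$ of degree at most $m$. It amounts to
$3m+2$ linear conditions on $3m+3$ coefficients, so it has a non-zero
solution. As $n>m$, the vanishing of one of $A,B,G$ would force the
vanishing of the other two. Hence $\phi=t^nA/G$ is a non-constant
function, and
$$
   W=(t^nA)'G-t^nAG'=-\big((1-t)^nB\big)'G+(1-t)^nBG'
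$$
is not zero. The two expressions show that $W$ is divisible by
$t^{n-1}(1-t)^{n-1}$. On the other hand
$$
   \deg W\le n+\deg A+\deg G-1\le2n-2 .
$$
Therefore $W$ is a constant multiple of $t^{n-1}(1-t)^{n-1}$, and
$\deg A=\deg G=m$.

Since $W$ vanishes to order exactly $n-1$ at $0$ and at $1$, we have
$A(0)G(0)\ne0$ and $B(1)G(1)\ne0$. A common root of $t^nA$ and $G$ would
be a root of $W$, so there is none. Thus $\phi$ has degree $n+m=d$, and
it fixes $0,1,\infty$ with index $n$. These points contribute
$3(n-1)=2d-2$ to the Hurwitz formula, which leaves no further
ramification.
\end{proof}

Each of the fibers $\phi^{-1}(b)$, for $b\in\{0,1,\infty\}$, thus
consists of the point $b$ and $m$ unramified points. The latter are
different from $0$, $1$ and $\infty$.

We use coordinates $(y,w)$ on $\PP^1\times\PP^1$ and put
$$
   T=\PP^1\setminus\{0,1,\infty\},\qquad U=T\times\Gm,\qquad
   h(y)=\frac{y^a}{(1-y)^{2a}} .
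$$
From now on $t$ also denotes the invertible function $w^n/h(y)$ on $U$.
The curve we are interested in is
$$
   C^\circ=\{\,(y,w)\in U\mid y=\phi(t)\,\}.
$$

\begin{proposition}\label{etale}
The curve $C^\circ$ is smooth and irreducible, and the projection
$y:C^\circ\to T$ is finite and \'etale of degree $nd$.
\end{proposition}

\begin{proof}
By Lemma \ref{belyi} the set $\phi^{-1}(T)$ is contained in $\Gm$ and is
finite and \'etale of degree $d$ over $T$. So the graph
$\{(\phi(t),t)\mid t\in\phi^{-1}(T)\}$ is a smooth closed curve in $U$.
The curve $C^\circ$ is its preimage under the map
$(y,w)\mapsto(y,w^n/h(y))$, which is a finite \'etale self-map of $U$ of
degree $n$. This proves everything except irreducibility.

As a cover of the $t$-line, $C^\circ$ is given by
\begin{equation}\label{cover}
   w^n=t\cdot h(\phi(t)).
\end{equation}
The right hand side has order $na+1$ at $t=0$. As this number is prime
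to $n$, the cover is irreducible.
\end{proof}

Let $\widehat C$ be the smooth projective model of $C^\circ$. We call
the points of $\widehat C\setminus C^\circ$ the \emph{branches} of
$C^\circ$. Each branch lies over a point $b\in\{0,1,\infty\}$ of the
$y$-line. At these three points we use the following local parameters
$u$ and integers $c$:
$$
\begin{array}{c|ccc}
   b & 0 & 1 & \infty\\ \hline
   u & y & 1-y & 1/y\\
   c & a & -2a & a
\end{array}
$$
In each case $c$ is prime to $n$, and
\begin{equation}\label{local h}
   h=u^c\cdot\eta(u)
\end{equation}
for a rational function $\eta$ with $\eta(0)=1$. The \emph{type} of a
branch is the vector $(\ord u,\ord w)\in\mathbb Z^2$, the orders being
taken on $\widehat C$.

\begin{proposition}\label{branches}
The branches of $C^\circ$ are the following:
\begin{itemize}
\item[\rm(i)]
   over each $b\in\{0,1,\infty\}$, exactly $m$ branches at which $t$
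   takes a value outside $\{0,1,\infty\}$; these $m$ values are
   distinct, and the branches have type $(n,c)$;
\item[\rm(ii)]
   over $b=1$, exactly $n$ branches with $t=1$, all of type $(n,-2a)$;
\item[\rm(iii)]
   over $b=0$, one branch with $t=0$, of type $(n^2,na+1)$;
\item[\rm(iv)]
   over $b=\infty$, one branch with $t=\infty$, of type $(n^2,na-1)$.
\end{itemize}
In particular, all types are primitive vectors.
\end{proposition}

\begin{proof}
Let $\tau\in\phi^{-1}(b)$ be a point of ramification index $e$. By
\eqref{local h} the right hand side of \eqref{cover} has order
$f=\ord_\tau t+ce$ at $\tau$. Over $\tau$ there are then
$\delta=\gcd(n,f)$ points of $\widehat C$, each with ramification index
$n/\delta$. They have type $(ne/\delta,f/\delta)$. In the four cases the
pair $(e,f)$ equals $(1,c)$, $(n,-2an)$, $(n,na+1)$ and $(n,na-1)$
respectively, and the assertion follows.
\end{proof}

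\section{Negative curves}

We denote by $F_k$ the Fibonacci numbers, so that $F_0=0$ and
$F_1=F_2=1$. The aim of this section is the following precise form of
our first theorem.

\begin{theorem}\label{negative}
Let $j\ge1$ and $n=F_{3j+1}$. For every $r\ge48j+2$ there is a blow-up
of the plane at $r$ distinct rational points which contains a smooth
irreducible curve, defined over $\Q$, of genus $\frac34(n-1)^2$ and
self-intersection $-n$.
\end{theorem}

For the moment we keep $n$ and $a$ as in Section 1. The complement of
$U$ in $\PP^1\times\PP^1$ consists of three fibers and two sections of
the projection $y$. We call it the \emph{boundary}, and we call its
nodes \emph{corners}. After blowing up a corner we take the reduced
preimage of the boundary as the new boundary. All corners arising in
this way are rational points.

Near the fiber $u=0$ such blow-ups are toric with respect to the
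coordinates $(u,w)$. The boundary components there correspond to
primitive vectors $v=(p,q)$ with $p\ge0$. We write $D_b(v)$ for the
component along which $u$ and $w$ have orders $p$ and $q$. At the
beginning the vectors are $(0,1)$, $(1,0)$ and $(0,-1)$, and blowing up
a corner inserts the sum of two adjacent vectors. The facts we need
about this process are collected in Lemma \ref{toric}.

Let $X_0$ be a surface obtained from $\PP^1\times\PP^1$ by blowing up
corners, on which the five components
\begin{equation}\label{five}
\begin{gathered}
   D_0(n,a),\qquad D_1(n,-2a),\qquad D_\infty(n,a),\\
   D_0(n^2,na+1),\qquad D_\infty(n^2,na-1)
\end{gathered}
\end{equation}
appear. Let $\Delta$ be its boundary, and let $C_0\subset X_0$ be the
closure of $C^\circ$.

\begin{lemma}\label{singular}
Every branch of $C^\circ$ meets $\Delta$ with intersection multiplicity
one. The curve $C_0$ has exactly one singular point $P$. This point is
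rational, and it is an ordinary $n$-fold point.
\end{lemma}

\begin{proof}
By Proposition \ref{branches} and Lemma \ref{toric}(ii), a branch of
type $v$ over $b$ is smooth on $X_0$ and meets $D_b(v)$ transversally at
a point which is not a corner. This is the first assertion. Since
$C^\circ$ is smooth, it remains to see which branches pass through a
common point.

Each of the last two components in \eqref{five} carries only one branch.
Consider then $D=D_b(n,c)$. Away from the corners, Lemma \ref{toric}(ii)
provides coordinates $(s,z)$ along $D$ such that
$$
   D=\{s=0\},\qquad z=w^nu^{-c}=t\cdot\eta(u),\qquad u=s^nz^{-\beta}
$$
for some integer $\beta$. In particular $t$ agrees with $z$ on $D$, so
that $(s,t)$ are local coordinates as well. By Proposition
\ref{branches}, the only branches that meet are the $n$ branches in
(ii). They pass through the rational point $P$ given by $t=1$ on
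$D_1(n,-2a)$.

Near $P$ the curve $C_0$ has the equation $u=1-\phi(t)$. This is of the
form
$$
   s^n=(t-1)^n\cdot(\text{unit}),
$$
and hence $P$ is an ordinary $n$-fold point.
\end{proof}

Let $X$ be the blow-up of $X_0$ at $P$, and let $C\subset X$ be the
proper transform of $C_0$.

\begin{proposition}\label{self}
The curve $C$ is smooth and irreducible of genus $3m^2$, and $C^2=-n$.
\end{proposition}

\proof
By Lemma \ref{singular} we have $C\simeq\widehat C$. Let $g$ be its
genus, and let $N=3m+n+2$ be the number of branches. The Euler number of
$T$ is $-1$, so Proposition \ref{etale} gives
\begin{equation}\label{hurwitz}
   2g-2+N=nd .
\end{equation}
Substituting $n=2m+1$ and $d=3m+1$ we find $g=3m^2$.

On $\PP^1\times\PP^1$ the sum of the canonical divisor and the boundary
is linearly equivalent to a fiber $\Phi$ of $y$. This relation is
preserved when a corner is blown up, and hence $K_{X_0}+\Delta\sim\Phi$.
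We have $\Phi\cdot C_0=nd$, and $\Delta\cdot C_0=N$ by Lemma
\ref{singular}. Together with \eqref{hurwitz} this yields
$$
   K_{X_0}\cdot C_0=nd-N=2g-2 .
$$
The arithmetic genus of $C_0$ is $g+\binom n2$, so the adjunction
formula shows that $C_0^2=n(n-1)$. Therefore
$$
   C^2=C_0^2-n^2=-n .
$$
\endproof

We turn to the number of blow-ups. For coprime positive integers $p,q$
define $\ell(p,q)=\ell(q,p)$ by
$$
   \ell(1,1)=1,\qquad \ell(p,q)=\ell(p-q,q)+1\quad\text{if }p>q .
$$
According to Lemma \ref{toric}(i), this many blow-ups produce the vector
$pv'+qv''$ from two adjacent vectors $v'$ and $v''$. Note that for
$k\ge3$ one has
\begin{equation}\label{fib length}
   \ell(F_k,F_{k-1})=\ell(F_k,F_{k-2})=k-1 .
\end{equation}

\begin{proposition}\label{count}
Let $k=3j+1$ with $j\ge1$, and take $n=F_k$ and $a=F_{k-1}$. Then $X_0$
can be obtained from $\PP^1\times\PP^1$ by $16j$ blow-ups.
\end{proposition}

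\begin{proof}
The choice is admissible, since consecutive Fibonacci numbers are
coprime and $F_k$ is odd when $k$ is not divisible by $3$.

We first treat the fibers over $0$ and $\infty$. Put $v_0=(0,1)$ and
$v_i=(F_i,F_{i-1})$ for $i\ge1$, so that $v_i=v_{i-1}+v_{i-2}$. In each
of the two fibers we insert successively $v_2,\dots,v_k$, which takes
$k-1$ blow-ups. The vector $v_k=(n,a)$ is then adjacent to $v_{k-1}$ and
to $v_{k-2}$. Cassini's identity $F_{k-1}^2-F_kF_{k-2}=(-1)^k$ gives
\begin{align}
   F_{k-2}\,v_k+F_k\,v_{k-1}&=\big(n^2,\ na-(-1)^k\big),\label{first}\\
   F_{k-1}\,v_k+F_k\,v_{k-2}&=\big(n^2,\ na+(-1)^k\big).\label{second}
\end{align}
One of these vectors is needed over $0$ and the other one over $\infty$.
By \eqref{fib length} each takes $k-1$ further blow-ups. So the two
fibers account for $4(k-1)=12j$ blow-ups.

Over $1$ we need the vector $n\cdot(1,0)+2a\cdot(0,-1)$. As
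$2F_{k-1}-F_k=F_{k-3}$, we have
$$
   \ell(n,2a)=1+\ell(F_k,F_{k-3}).
$$
For $k\ge7$ the identity $F_k=4F_{k-3}+F_{k-6}$ shows that
$$
   \ell(F_k,F_{k-3})=4+\ell(F_{k-3},F_{k-6}).
$$
Since $\ell(F_4,F_1)=\ell(3,1)=3$, we obtain $\ell(n,2a)=4j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{negative}]
By Propositions \ref{self} and \ref{count} there is a curve $C$ with the
required genus and self-intersection on a surface $X$ that is obtained
from $\PP^1\times\PP^1$ by $16j+1$ blow-ups at rational points. As
$3(16j+1)-1=48j+2$, Lemma \ref{distinct} provides a blow-up $Y$ of the
plane at $r$ distinct rational points and a birational morphism $Y\to X$
which is an isomorphism over a neighborhood of $C$. The preimage of $C$
is the desired curve.
\end{proof}

The first theorem of the introduction is an immediate consequence. Given
$r\ge50$, take
\begin{equation}\label{choice}
   j=\Big\lfloor\frac{r-2}{48}\Big\rfloor\ge\frac{r-49}{48} .
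\end{equation}
From $F_4=3$ and $F_{k+3}\ge4F_k$ for $k\ge4$ we get
$$
   F_{3j+1}\ge\tfrac34\cdot4^j\ge2^{\,r/24-3}.
$$

Harbourne constants are often considered only for the set of singular
points of the curve. This restriction does not affect the conclusion.

\begin{corollary}
Let $j\ge4$. There is an irreducible plane curve $\Gamma$ over $\Q$ with
at most $48j+2$ singular points, all of them rational, such that
$$
   H(\Gamma,\Sing\Gamma)\le1-\frac{F_{3j+1}}{48j+2} .
$$
\end{corollary}

\begin{proof}
Put $r=48j+2$ and $n=F_{3j+1}$, and note that $n>r$ for $j\ge4$. The
curve of Theorem \ref{negative} has positive genus, so its image
$\Gamma$ in the plane is a curve. The proper transform of $\Gamma$ is
smooth, and hence all singular points of $\Gamma$ are among the $r$
blown-up points. At the other blown-up points $\Gamma$ has multiplicity
at most one. Therefore
$$
   (\deg\Gamma)^2-\sum_{p\in\Sing\Gamma}(\mult_p\Gamma)^2\le r-n<0 .
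$$
In particular $\Gamma$ is singular. Dividing by the number of singular
points, which is at most $r$, gives the claim.
\end{proof}

\begin{example}
For $j=5$ Theorem \ref{negative} gives a curve of self-intersection
$-987$ on a blow-up at $242$ rational points. Its Harbourne constant
with respect to these points is already less than $-4$. For $j=6$ and
$j=7$ the values are $-4181/290<-14$ and $-17711/338<-52$.
\end{example}

\begin{remark}\label{limit}
No other choice of $n$ and $a$ can improve the order of growth. The
fiber of $X_0$ over $1$ has a component of multiplicity $n$, and a
blow-up at most doubles the largest multiplicity in the fiber. So at
least $\log_2n$ blow-ups are needed to construct $X_0$.
\end{remark}

\section{Seshadri constants}

The negativity of $C$ can be traded for a singular point of high
multiplicity. In this way we obtain:

\begin{theorem}\label{seshadri}
Let $j\ge1$ and $i=\lfloor(3j+1)/2\rfloor$. For every $r\ge48j+2$ there
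are a blow-up $Y$ of the plane at $r$ distinct rational points, an ample
line bundle $L$ on $Y$, and a point $x\in Y(\Q)$ such that
$$
   \eps(L,x)\le\frac1{F_i} .
$$
\end{theorem}

We use the surface $X$ constructed from Proposition \ref{count}, with
$k=3j+1$. Observe that $2\le i\le k-1$.

\begin{proposition}\label{cusp}
There is a surface $X'$, obtained from $\PP^1\times\PP^1$ by $16j+1-i$
blow-ups at rational points, with an irreducible curve $C'$, a rational
point $x$ and a divisor $M$ such that
$$
   C'^2<0,\qquad \mult_xC'=F_i,\qquad M\cdot C'=1 .
$$
\end{proposition}

\begin{proof}
Consider the $k-1$ blow-ups that produce the vector \eqref{second} from
$v_k$ and $v_{k-2}$. The only branch that passes through their centers
is the branch of type \eqref{second}, since the other branches over the
same point $b$ meet $D_b(v_k)$ away from the corners. Write the type of
this branch in terms of the two adjacent vectors at each step. The
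coefficients are
$$
   \{F_k,F_{k-1}\},\ \{F_{k-1},F_{k-2}\},\ \dots,\ \{F_2,F_1\}.
$$
By Lemma \ref{toric}(iii) the multiplicities of the curve at the centers
are thus $F_{k-1},\dots,F_1$.

Let $X'$ be constructed like $X$, but with the last $i$ of these
blow-ups omitted. Let $C'\subset X'$ be the image of $C$, and let $x$ be
the first omitted center. Then $x$ is a corner, hence rational, and
$\mult_xC'=F_i$. Moreover
$$
   C'^2=C^2+F_1^2+\dots+F_i^2=-F_k+F_iF_{i+1}.
$$
This number is negative, because
$F_k\ge F_{2i}=F_i(F_{i-1}+F_{i+1})$ and $i\ge2$.

Finally, let $M$ be the boundary component belonging to the vector
\eqref{first}. It lies in the other one of the fibers over $0$ and
$\infty$, which has not been changed. Exactly one branch meets $M$, and
it does so transversally.
\end{proof}

\begin{proof}[Proof of Theorem \ref{seshadri}]
Lemma \ref{distinct} gives a blow-up $Y$ of the plane at $r$ distinct
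rational points and a birational morphism $\sigma:Y\to X'$ which is an
isomorphism over a neighborhood of $C'$. We identify $C'$ and $x$ with
their preimages. Then $\sigma^*M\cdot C'=1$, and by Lemma \ref{ample}
there is an ample line bundle $L$ on $Y$ with $L\cdot C'=1$. It follows
that
$$
   \eps(L,x)\le\frac{L\cdot C'}{\mult_xC'}=\frac1{F_i},
$$
as claimed.
\end{proof}

To deduce the second theorem of the introduction, let $\gamma$ be the
golden ratio and choose $j$ as in \eqref{choice}. We have $i\ge3j/2$,
$\gamma^{3/2}>2$ and $\gamma^2<3$. Hence
$$
   F_i\ge\gamma^{i-2}>\tfrac13\cdot2^j\ge2^{\,r/48-3}.
$$

\section{Auxiliary results}

The first lemma records standard facts on toric surfaces (see
\cite[Chapter 2]{Ful}). We use the notation of Section 2 and work near
one of the three fibers. Two adjacent vectors always form a basis of
$\mathbb Z^2$.

\begin{lemma}\label{toric}
Consider a surface obtained from $\PP^1\times\PP^1$ by blowing up
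corners.
\begin{itemize}
\item[\rm(i)]
   Let $v',v''$ be adjacent vectors and $p,q$ coprime positive integers.
   Then the vector $pv'+qv''$ is produced by $\ell(p,q)$ further
   blow-ups of corners.
\item[\rm(ii)]
   Let $D=D_b(p,q)$ be a boundary component with $p>0$, and choose
   integers $\alpha,\beta$ with $\alpha p+\beta q=1$. Then
   $s=u^\alpha w^\beta$ and $z=w^pu^{-q}$ are coordinates along the
   complement of the corners in $D$. This complement is given by $s=0$,
   the function $z$ maps it isomorphically onto $\Gm$, and
   $u=s^pz^{-\beta}$. A branch of type $(p,q)$ over $b$ is smooth and
   meets $D$ transversally at a point which is not a corner.
\item[\rm(iii)]
   In the situation of {\rm(i)}, a branch of type $pv'+qv''$ over $b$
   passes through the corner $D_b(v')\cap D_b(v'')$ with multiplicity
   $\min(p,q)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The first blow-up inserts $v'+v''$, which settles the case $p=q=1$.
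If, say, $p>q$, then $pv'+qv''=(p-q)v'+q(v'+v'')$, and we conclude by
induction.

(ii) The monomials $s$ and $z$ generate the group of Laurent monomials
in $u$ and $w$, and their orders along $D$ are $1$ and $0$. So the toric
chart of the ray through $(p,q)$ has the coordinate ring
$\Q[s,z,z^{-1}]$. On a branch of type $(p,q)$ we likewise have
$\ord s=1$ and $\ord z=0$.

(iii) The monomials dual to the basis $v',v''$ are local coordinates at
the corner. Their orders on the branch are $p$ and $q$.
\end{proof}

Next we replace infinitely near points by distinct ones. The argument is
the classical use of quadratic transformations.

\begin{lemma}\label{distinct}
Let $X$ be obtained from $\PP^1\times\PP^1$ by $s\ge1$ successive
blow-ups at rational points, let $Z\subsetneq X$ be a closed subset, and
let $r\ge3s-1$. Then there are a blow-up $Y$ of the plane at $r$
distinct rational points and a birational morphism $Y\to X$ over $\Q$
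which is an isomorphism over a neighborhood of $Z$.
\end{lemma}

\begin{proof}
It suffices to find $Y$ with at most $3s-1$ points, since we can then
blow up additional rational points away from $Z$ and from the
exceptional curves. We use induction on $s$. For $s=1$ the surface $X$
is itself the blow-up of the plane at two rational points.

Let now $X$ be the blow-up of $X_1$ at a rational point $p$, and let
$Z_1$ be the union of $p$ and the image of $Z$. By induction there is a
birational morphism $Y_1\to X_1$ which is an isomorphism near $Z_1$,
where $\pi:Y_1\to\PP^2$ is the blow-up of a set $\Sigma$ of at most
$3s-4$ rational points. We view $Z_1$ as a subset of $Y_1$. If
$\pi(p)\notin\Sigma$, we take for $Y$ the blow-up of $Y_1$ at $p$.

Otherwise $p$ is a tangent direction at a point $p_1\in\Sigma$. As
rational points are dense, we can choose $q_1,q_2\in\PP^2(\Q)$ outside
$\pi(Z_1)$ such that $p_1,q_1,q_2$ form a triangle whose sides contain
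no point of $\Sigma\setminus\{p_1\}$, and such that neither side through
$p_1$ has the direction $p$. Let $Y$ be the blow-up of $Y_1$ at $q_1$,
$q_2$ and $p$. It maps to $X$, isomorphically near $Z$.

Let $S$ be the blow-up of the plane at $p_1,q_1,q_2$. Then $Y$ is the
blow-up of $S$ at $p$ and at the points of $\Sigma\setminus\{p_1\}$.
These are distinct points of $S$, and none of them lies on the proper
transforms of the three sides. Contracting those three curves gives a
second morphism $S\to\PP^2$ over $\Q$. It exhibits $Y$ as the blow-up of
the plane at $|\Sigma|+3$ distinct rational points.
\end{proof}

The last lemma rests on the nef divisor orthogonal to a negative curve
that is used in \cite[Section 1]{BKS} to construct Zariski chambers.

\begin{lemma}\label{ample}
Let $C$ be an irreducible curve with $C^2<0$ on a smooth projective
surface, and let $M$ be a divisor with $M\cdot C>0$. Then there is an
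ample divisor $L$ with $L\cdot C=M\cdot C$.
\end{lemma}

\begin{proof}
Take an ample divisor $A$. The divisor $Q=(-C^2)A+(A\cdot C)C$ satisfies
$Q\cdot C=0$. Choose an integer $\lambda>0$ such that
$A'=M+\lambda(-C^2)A$ is ample, and put
$$
   L=M+\lambda Q=A'+\lambda(A\cdot C)C .
$$
The first expression shows that $L\cdot C=M\cdot C>0$, and the second
one that $L$ is positive on all other irreducible curves. Consequently
$L^2=L\cdot A'+\lambda(A\cdot C)(L\cdot C)>0$, and $L$ is ample by the
Nakai--Moishezon criterion.
\end{proof}

\end{document}
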